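\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathsf e}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Li}{Li}

\title{Cauchy fluctuations of critical Gaussian multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
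Consider a log-correlated Gaussian field in dimension $d$, regularised at scale $e^{-t}$, and let $\mu_t$ be its normalised exponential at the critical parameter. It is known that $\sqrt t\,\mu_t$ converges in probability to the critical chaos $M$. We determine the size and the law of the error: for a cube $A$, the variable $\sqrt t\,(\sqrt t\,\mu_t(A)/M(A)-1)$ converges in distribution to $(\pi\mathcal C+\log 2)/\sqrt{\pi d}$, where $\mathcal C$ is a standard Cauchy variable independent of the field. The limit depends neither on the covariance nor on the mollifier. For the derivative normalisation, we obtain a $1$-stable limit after a logarithmic correction. This shows that the fluctuations found by Maillard and Pain in branching Brownian motion are universal. The results cover the critical Liouville measure and extend to the random Euler product model of the zeta function.
\end{abstract}

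\section{Introduction and results}
\subsection{Introduction}

Gaussian multiplicative chaos, introduced by Kahane \cite{Kahane}, is the random measure obtained by exponentiating a log-correlated Gaussian field. It is the area measure of Liouville quantum gravity, and its critical version governs the extreme values of the field. Formally, let $U\subset\R^d$ be a domain and let $\Gamma$ be a centred Gaussian field on $U$ with covariance
\begin{equation}\label{eq:cov}
\log\frac1{|x-y|}+g(x,y),\qquad g\in H^s_{\rm loc}(U\times U)\text{ for some }s>d.
\end{equation}
In particular $g$ is locally H\"older continuous. The planar Gaussian free field is an example.

Since $\Gamma$ is only a distribution, it has to be regularised. We call a family $(\rho_t)$ of signed measures \emph{admissible} if, for some $C_0$ and all large $t$, the measure $\rho_t$ has integral $1$, has total variation at most $t^{C_0}$, is supported in the ball $B(0,t^{C_0}e^{-t})$, and satisfies
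\[
\iint\log\frac1{|x-y|}\,\rho_t(\mathrm dx)\rho_t(\mathrm dy)=t+O(\log t),
\]
the integral being absolutely convergent. This includes compactly supported smooth mollifiers at scale $e^{-t}$, and circle averages in the plane. Put $\Gamma_t=\Gamma*\rho_t$, $\gamma=\sqrt{2d}$, $c_0=\sqrt{2/\pi}$, and
\begin{equation}\label{eq:def}
\mu^\Gamma_t(\mathrm dx)=e^{\gamma\Gamma_t(x)-d\Var\Gamma_t(x)}\dd x,\qquad
D^\Gamma_t=(\gamma\Var\Gamma_t-\Gamma_t)\,\mu^\Gamma_t .
\end{equation}
Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV1,DRSV2} constructed the critical chaos for star-scale invariant fields. Their results were extended in \cite{Powell,JSW,Lacoin}. For the usual mollifiers, there is a random measure $D^\Gamma$ with full support such that
\begin{equation}\label{eq:known}
D_t^\Gamma\xrightarrow[t\to\infty]{\Prob}D^\Gamma,\qquad
\sqrt t\,\mu_t^\Gamma\xrightarrow[t\to\infty]{\Prob}M^\Gamma:=c_0D^\Gamma .
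\end{equation}
Our proof gives \eqref{eq:known} for every admissible family.

For branching Brownian motion (BBM), the errors in the analogous limits are understood. Confirming predictions of Mueller and Munier \cite{MM}, Maillard and Pain \cite{MP1,MP2} proved that they are of order $t^{-1/2}$ and asymptotically $1$-stable. Their proofs rest on the branching property. To our knowledge, whether this behaviour persists for log-correlated fields has remained open, even for a single example. We answer this question for all fields of the form \eqref{eq:cov}.

\subsection{Main results}

A \emph{test function} is a real random function $f$ that is almost surely H\"older continuous on a deterministic closed cube $\Q$, vanishes outside $\Q$, and vanishes outside a deterministic compact subset of $U$. It may depend on $\Gamma$. We write $\sigma(f)=\int f\dd\sigma$. For real random variables $V_t$ and a complex random variable $\Theta$, we write $V_t\rightsquigarrow\Theta$ if
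\[
\E[\xi e^{iV_t}]\longrightarrow\E[\xi e^{\Theta}]\qquad\text{for every bounded random variable }\xi .
\]
Since multiples of test functions are test functions, the statements below express stable convergence in law.

\begin{theorem}\label{th:cauchy}
Let $\Gamma$ satisfy \eqref{eq:cov} and let $(\rho_t)$ be admissible. For every test function $f$, as $t\to\infty$,
\[
\sqrt t\left(\sqrt t\,\mu_t^\Gamma(f)-M^\Gamma(f)\right)\rightsquigarrow
\frac{-\pi M^\Gamma(|f|)+i(\log2)M^\Gamma(f)}{\sqrt{\pi d}} .
\]
\end{theorem}

Thus, given the field, the limiting error is a Cauchy noise with intensity proportional to $M^\Gamma$, plus a drift. Taking $f=\lambda\one_A/M^\Gamma(A)$ gives the following.

\begin{corollary}
For every closed cube $A\subset U$, jointly with $\Gamma$,
\[
\sqrt t\left(\frac{\sqrt t\,\mu_t^\Gamma(A)}{M^\Gamma(A)}-1\right)\xrightarrow[t\to\infty]{d}\frac{\pi\mathcal C+\log2}{\sqrt{\pi d}},
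\]
where $\mathcal C$ is a standard Cauchy variable independent of $\Gamma$.
\end{corollary}

In the derivative normalisation the limit is totally asymmetric, and a logarithmic correction appears. Define
\[
b_t=\frac{\log t}{2\gamma},\qquad \Psi_0(v)=-\frac{\pi}{2\gamma}|v|-\frac i\gamma\,v\log|v|\quad(v\in\R).
\]

\begin{theorem}\label{th:stable}
There is a real constant $\kappa_d$, depending only on $d$, such that under the assumptions of Theorem~\ref{th:cauchy},
\begin{multline*}
\sqrt t\left(D^\Gamma(f)-D_t^\Gamma(f)\right)+b_tM^\Gamma(f)\\
\rightsquigarrow\int\Big[\Psi_0(f(x))+i\Big(\kappa_d-\frac\gamma2\,g(x,x)\Big)f(x)\Big]M^\Gamma(\mathrm dx).
\end{multline*}
\end{theorem}

The Cauchy law is not confined to Gaussian fields. Let $(\omega_p)$ be independent variables indexed by the primes and uniform on the unit circle, and put
\[
\zeta_y(x)=\prod_{p\le y}\left(1-\omega_pp^{-1/2-ix}\right)^{-1},\qquad
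m_y(\mathrm dx)=\sqrt{\log\log y}\,\frac{|\zeta_y(x)|^2}{\E|\zeta_y(x)|^2}\dd x .
\]
Saksman and Webb \cite{SW} proved that $m_y$ converges in law. Gorodetsky and Wong \cite{GW} proved that it converges in probability to a measure $m_\infty$; see also \cite{HKK}.

\begin{theorem}\label{th:euler}
For every test function $f$ on $\R$, as $y\to\infty$,
\[
\sqrt{\log\log y}\,\big(m_y(f)-m_\infty(f)\big)\rightsquigarrow
\frac{-\pi m_\infty(|f|)+i(\log2)m_\infty(f)}{\sqrt\pi}.
\]
\end{theorem}

\subsection{Discussion and related work}

First, observe that moments say nothing about these errors. The mean of $\sqrt t\,\mu_t^\Gamma(A)$ is of order $\sqrt t$, because of rare points at which the field is too large. Flath \cite{Flath} meets the same obstacle when counting the particles of a BBM at a sublinear distance from the tip. Following \cite{ABK,GKS}, he localises the paths behind a barrier, computes a conditional expectation at an earlier time, and controls the difference through the pairs of particles that split late. He also shows that almost sure convergence can fail, because the maximum occasionally rises to $\sqrt2t-\log t/(2\sqrt2)$.

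We take both ideas from \cite{Flath}, and place the barrier at the level of these excursions, which in our notation is the depth $b_t$. Heuristically, the field reaches this depth at a bounded number of places at scales $e^{-rt}$ with $r$ of order one, with intensity proportional to
\[
\nu(\mathrm dr)=\tfrac12r^{-3/2}\dd r .
\]
Each excursion adds to the chaos a mass of order $t^{-1/2}$, with a tail of index $1$. It adds $(1-r)^{-1/2}$ times as much to $\sqrt t\,\mu_t$ if $r<1$, and nothing if $r>1$. The error should therefore be the integral of
\[
w(r)=(1-r)^{-1/2}\one_{r<1}-1
\]
against a $1$-stable noise. The identity $\int w\dd\nu=0$ makes the tails symmetric and removes every non-universal constant.

This picture is due to Maillard and Pain \cite{MP1,MP2}, whose work is the closest to ours. We also borrow from them the way increments are recovered from one-time limits. For the derivative martingale of branching random walks, see \cite{BIM,HRS}, and for related fluctuations in BBM, see \cite{CP}. For BBM, the proof splits the process into independent subtrees along a stopping line. No such splitting is available for a continuous field. We replace it by two estimates. The first is an $L^p$ bound, with $p$ close to $1$, for all martingales built from space-time harmonic functions (Lemma~\ref{lem:block}). It holds in a dual H\"older norm, which is what allows us to change the covariance. The second is a two-term expansion of the Laplace functional of the chaos (Lemmas~\ref{lem:additive} and~\ref{lem:psi}).

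The first term of that expansion corresponds to the known tail of the critical chaos \cite{BKNSW,Wong}, but we need the second term as well. We obtain it from a Poisson equation, as Durrett and Liggett \cite{DL} and the authors of \cite{BIM} do on trees. The use of joint moments across a hyperplane goes back to Barral and Jin \cite{BJ}. We do not compute $\kappa_d$.

\subsection{A conjecture}

Our results concern a typical large $t$. For branching random walks, the analogue of the second limit in \eqref{eq:known} does not hold almost surely \cite{AS}, and Hu \cite{Hu} found an integral test for the exceptional times. We expect that the same test holds here.

\begin{conjecture}
Let $\rho_t$ be a smooth mollifier at scale $e^{-t}$, let $A\subset U$ be a closed cube, and let $\epsilon(t)$ decrease to $0$. Almost surely, $\limsup_{t\to\infty}\epsilon(t)\sqrt t\,\mu_t^\Gamma(A)$ is $0$ or $\infty$ according as $\int^\infty\epsilon(t)\dd t/t$ converges or diverges.
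\end{conjecture}

\section{Proof of the main results}\label{sec:main}

We state four intermediate results for one reference field and deduce the theorems from them. Their proofs are given in Section~\ref{sec:props}.

Fix a smooth, radial, positive definite function $k$ on $\R^d$, supported in the unit ball, with $k(0)=1$. Let $(\phi_s(x))$ be the centred Gaussian field with
\[
\E[\phi_s(x)\phi_{s'}(y)]=\int_0^{s\wedge s'}k(e^v(x-y))\dd v,
\]
taken continuous in $s$ and smooth in $x$, and let $(\F_s)$ be its filtration. Its limit $\phi$ as $s\to\infty$ has covariance $\log(1/|x-y|)+g_0(x-y)$, where $g_0(x)=g_0(0)+\int_0^1(1-k(vx))\dd v/v$ is smooth. Define
\[
X_s(x)=\gamma s-\phi_s(x),\qquad \mu_s(\mathrm dx)=e^{ds-\gamma X_s(x)}\dd x,\qquad D_s=X_s\,\mu_s .
\]
Let $D$ be the limit of $D_s$ (see Section~\ref{sec:tools}) and put $M=c_0D$. The two errors to be studied are the signed measures
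\[
S_t(r)=\sqrt t\,(D-D_{rt}+b_t\mu_{rt})\quad(r>0),\qquad Y_t=\sqrt t\,(\sqrt t\,\mu_t-M).
\]
We set $S_t(\infty)=0$.

Fix a closed cube $\Q$ and $\alpha\in(0,1)$; constants may depend on both. Let $\mathcal D_l$ be the partition of $\Q$ into $2^{ld}$ equal cubes. For a signed measure $\sigma$, put
\[
\|\sigma\|=\sum_{l\ge0}2^{-\alpha l}\sum_{A\in\mathcal D_l}|\sigma(A)| .
\]
Clearly $\|\sigma\|\le C|\sigma|(\Q)$. Writing $f$ as the telescoping sum of its averages on the $\mathcal D_l$ gives
\begin{equation}\label{eq:dual}
|\sigma(f\one_\Q)|\le C\|f\|_{C^\alpha(\Q)}\|\sigma\| .
\end{equation}

We first localise the paths. Let $I_s=\min_{x\in\Q}X_s(x)$ and $a\ge1$. For the integers $j$ such that $T_j:=2^jt\ge2$, put
\[
\ell_j=\max\Big\{-a,\ b_{T_j}-a-\frac2\gamma\log(1+|j|)\Big\}.
\]
Define the events
\[
\Omega_a=\{I_s>-a\ \ \forall s\ge0\},\qquad
\Omega_{t,a}=\Omega_a\cap\bigcap_j\{I_s>\ell_j\ \ \forall s\ge T_j/2\}.
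\]

\begin{proposition}\label{prop:loc}
Uniformly in $a\ge1$ and $t\ge2$, we have $\Prob(\Omega_a^c)\le Ce^{-\gamma a}$ and $\Prob(\Omega_{t,a}^c)\le Cae^{-\gamma a}$.
\end{proposition}

The next proposition expresses $Y_t$ through the increments of $S_t$. For $0<\delta<1/2$ and $n\ge1$, let $r_m=\delta+m(1-2\delta)/n$ and
\[
Y_t^{\delta,n}=c_0\sum_{m=0}^{n-1}w(r_m)\big(S_t(r_m)-S_t(r_{m+1})\big)-c_0S_t(1).
\]

\begin{proposition}\label{prop:conc}
For each $r>0$, the variables $\|S_t(r)\|$ are tight as $t\to\infty$. Moreover, for every $\eta>0$,
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\limsup_{t\to\infty}\Prob\big(\|Y_t-Y_t^{\delta,n}\|>\eta\big)=0 .
\]
\end{proposition}

In particular $\|Y_t\|$ is tight. By \eqref{eq:dual} and positivity, it follows that
\begin{equation}\label{eq:SH}
\sqrt t\,\mu_t(f\one_\Q)\xrightarrow[t\to\infty]{\Prob}M(f\one_\Q)
\end{equation}
for every continuous, possibly random, function $f$ on $\Q$. The law of $S_t(r)$ is found by conditioning at time $rt$.

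\begin{proposition}\label{prop:cond}
There is a real constant $\beta$, depending only on $k$, with the following property. Put $\Psi(v)=\Psi_0(v)+i\beta v$. For every $r>0$ and every deterministic real $f$ that is smooth on $\Q$ and vanishes outside $\Q$,
\[
\E\big[e^{iS_t(r)(f)}\mid\F_{rt}\big]\xrightarrow[t\to\infty]{\Prob}\exp\big(r^{-1/2}M(\Psi(f))\big).
\]
\end{proposition}

Finally, the choice of regularisation has no effect at this precision. Let $\mu_t^\phi$ and $D_t^\phi$ be given by \eqref{eq:def} with $\Gamma=\phi$.

\begin{proposition}\label{prop:moll}
For every admissible family, $t\|\mu_t^\phi-\mu_t\|$ and $t\|D_t^\phi-D_t\|$ tend to $0$ in probability.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:cauchy}]
\emph{Step 1: the reference field.} Let $f$ be as in Proposition~\ref{prop:cond}, and put $\Theta=M(\Psi(f))$, so that $\re\Theta\le0$. By martingale convergence, a fixed bounded $\F_\infty$-measurable variable can be taken out of $\E[\,\cdot\mid\F_{rt}]$ at a cost that vanishes in $L^1$. For $r<r'$, the increment $V=(S_t(r)-S_t(r'))(f)$ is $\F_{r't}$-measurable. Conditioning first at time $r't$ and applying Proposition~\ref{prop:cond} twice, we get
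\[
e^{r^{-1/2}\Theta}=\E\big[e^{iV}e^{iS_t(r')(f)}\mid\F_{rt}\big]+o(1)
=e^{r'^{-1/2}\Theta}\,\E\big[e^{iV}\mid\F_{rt}\big]+o(1)
\]
in probability. Hence $\E[e^{iV}\mid\F_{rt}]\to\exp(\nu([r,r'])\Theta)$. This also holds for $r'=\infty$. By successive conditioning, for $0<s_0<\dots<s_N\le\infty$ and smooth $f_m$,
\begin{equation}\label{eq:joint}
\sum_{m<N}\big(S_t(s_m)-S_t(s_{m+1})\big)(f_m)\rightsquigarrow\sum_{m<N}\nu([s_m,s_{m+1}])\,M(\Psi(f_m)).
\end{equation}
Here a general $\xi$ is first replaced by $\E[\xi\mid\F_\infty]$. We apply \eqref{eq:joint} to $Y_t^{\delta,n}(f)$, and let $n\to\infty$ and then $\delta\to0$. Proposition~\ref{prop:conc} yields
\[
Y_t(f)\rightsquigarrow\int_0^\infty M\big(\Psi(c_0w(r)f)\big)\,\nu(\mathrm dr).
\]
On $(0,1)$, the substitution $z=(1-\sqrt{1-r})/\sqrt r$ gives $w\dd\nu=\mathrm dz$ and $w=2z^2/(1-z^2)$, with $z\in(0,1)$. On $(1,\infty)$ we have $w=-1$, and $\nu$ has mass $1$. Therefore
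\[
\int w\dd\nu=0,\quad\int|w|\dd\nu=2,\quad\int w\log|w|\dd\nu=\int_0^1\log\frac{2z^2}{1-z^2}\dd z=-\log2 .
\]
Since $c_0/\gamma=(\pi d)^{-1/2}$, we obtain
\begin{equation}\label{eq:star}
Y_t(f)\rightsquigarrow\frac{-\pi M(|f|)+i(\log2)M(f)}{\sqrt{\pi d}},\qquad S_t(1)(f)\rightsquigarrow M(\Psi(f)).
\end{equation}

\emph{Step 2: random test functions.} Let $f$ be a test function. Outside an event of arbitrarily small probability, $f\in C^{2\alpha}(\Q)$ for some deterministic $\alpha>0$. On that event, $f$ is a limit in probability, in the $C^\alpha$ norm, of random functions that take finitely many smooth values. For such functions \eqref{eq:star} holds, by absorbing indicators into $\xi$. The bound \eqref{eq:dual} and the tightness of $\|Y_t\|$ and $\|S_t(1)\|$ then give \eqref{eq:star} for $f$.

\emph{Step 3: a general field.} By Theorem~\ref{th:JSW}, after extending the probability space, we may assume that $\Gamma=\phi+\Lambda$ near the support of $f$, with $\Lambda$ H\"older continuous. Put
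\[
\Delta(x)=g(x,x)-g_0(0),\qquad F=e^{\gamma\Lambda-d\Delta}.
\]
Below, $\varepsilon_t$ denotes any function that is $O(e^{-ct})$ on the support of $f$, with possibly random constants. Admissibility and H\"older continuity give $\Gamma_t=\phi*\rho_t+\Lambda+\varepsilon_t$ and $\Var\Gamma_t=\Var(\phi*\rho_t)+\Delta+\varepsilon_t$. Thus
\begin{equation}\label{eq:change}
\mu_t^\Gamma=(1+\varepsilon_t)F\mu_t^\phi,\qquad
D_t^\Gamma=(1+\varepsilon_t)F\big(D_t^\phi+(\gamma\Delta-\Lambda+\varepsilon_t)\mu_t^\phi\big).
\end{equation}
Since $\E\mu_t^\phi(\Q)=O(1)$ and $\E|D_t^\phi|(\Q)=O(\sqrt t)$, the terms containing $\varepsilon_t$ are negligible. By Proposition~\ref{prop:moll}, \eqref{eq:known} holds with $M^\Gamma=FM$, and
\[
\sqrt t\left(\sqrt t\,\mu_t^\Gamma(f)-M^\Gamma(f)\right)=Y_t(fF)+o(1)
\]
in probability. Step 2, applied to $fF$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
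The tightness of $\|Y_t\|$ gives $b_tM(fF)=b_t\sqrt t\,\mu_t(fF)+o(1)$. By \eqref{eq:change}, \eqref{eq:SH} and Proposition~\ref{prop:moll}, the variable in the theorem therefore equals
\[
S_t(1)(fF)-M^\Gamma\big(f(\gamma\Delta-\Lambda)\big)+o(1).
\]
Now $\Psi(fF)=F\,(\Psi(f)-i\gamma^{-1}f\log F)$, and $\gamma^{-1}\log F+\gamma\Delta-\Lambda=\gamma\Delta/2$. The result follows from \eqref{eq:star}, with $\kappa_d=\beta+\gamma g_0(0)/2$. The kernel $k$ was fixed in terms of $d$ alone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:euler}]
The idea of a Gaussian coupling is from \cite{SW}; we need one with a rate. By the strong invariance principle for bounded independent identically distributed vectors \cite{Einmahl}, there is a complex Brownian motion $W$, with $\E|W_u|^2=u$, such that $\sum_{p\le u}\omega_p=W_{\pi(u)}+O(u^{1/3})$ almost surely. Let $\Li(u)=\int_e^u\mathrm dv/\log v$. The prime number theorem and the modulus of continuity of $W$ give
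\[
\sum_{p\le u}\omega_p-W_{\Li(u)}=O\big(\sqrt u\,e^{-c\sqrt{\log u}}\big)\qquad\text{a.s.}
\]
Also $\sum_{p\le u}\omega_p^2=O(u^{2/3})$ almost surely. Put $t=\log\log y$, and
\[
\Gamma^{(t)}(x)=\sqrt2\,\re\int_e^yu^{-1/2-ix}\dd W_{\Li(u)}=\sqrt2\,\re\int_1^{e^t}e^{-ivx}\,\frac{\mathrm dW'_v}{\sqrt v},
\]
where $W'$ is another complex Brownian motion. Expand $\log\zeta_y$ in prime powers and sum by parts. This shows that $\log|\zeta_y|^2-\sqrt2\,\Gamma^{(t)}$ converges locally in $C^1$, almost surely, at rate $e^{-c\sqrt{\log y}}$. The quantity $e^{-t}\E|\zeta_y|^2$ converges at the same rate. Hence, for a positive random $C^1$ function $F$,
\begin{equation}\label{eq:euler}
m_y(\mathrm dx)=(1+O(t^{-2}))\,F(x)\sqrt t\,e^{\sqrt2\,\Gamma^{(t)}(x)-t}\dd x\qquad\text{on }\Q .
\end{equation}

The field $\Gamma=\Gamma^{(\infty)}$ has covariance $\int_1^\infty\cos(v(x-x'))\dd v/v$, which is of the form \eqref{eq:cov} with $g$ smooth. Let $K=t^{20}$, and let $\vartheta$ be smooth, even, supported in $[-1,1]$ and equal to $1$ near $0$. Let $\rho_t$ have density $\vartheta(e^tx/K)\sin(e^tx)/(\pi x)$, normalised to have integral $1$. Its Fourier transform at frequency $e^tz$, for $z>0$, is
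\[
\one_{z\le1}\big(1+O(K^{-2})\big)+O\big((1+K|z-1|)^{-2}\big).
\]
Thus $\Gamma*\rho_t-\Gamma^{(t)}$ has variance $O(1/K)$, and its derivative has variance $O(e^{2t}/K)$. It follows that $\Var(\Gamma*\rho_t)=t+O(t^{-2})$, and so $(\rho_t)$ is admissible. By Lemma~\ref{lem:morrey}(ii), $\sup_\Q|\Gamma*\rho_t-\Gamma^{(t)}|\le t^{-2}$ with probability tending to $1$. On this event, \eqref{eq:euler} reads $m_y=(1+O(t^{-2}))F\sqrt t\,\mu_t^\Gamma$. Therefore $m_\infty=FM^\Gamma$, and Theorem~\ref{th:cauchy}, applied to $fF$, gives the result.
\end{proof}

\section{Brownian estimates and toolbox}\label{sec:tools}

We collect here the results used in the proofs. Throughout, $B$ is a standard Brownian motion started at $0$.

\begin{theorem}[Theorem A, \cite{JSW}]\label{th:JSW}
Let $U'$ be a bounded domain whose closure lies in $U$. Two fields on $U$ satisfying \eqref{eq:cov} can be coupled so that their difference on $U'$ is almost surely a H\"older continuous function.
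\end{theorem}

From \cite{DRSV1} we use that, almost surely, $\mu_s\to0$ locally and $D_s$ converges to a positive measure $D$ with full support. The convergence holds weakly and on each fixed box. The measure $D$ is stationary, so it does not charge a fixed hyperplane, and its restrictions to sets at distance at least $1$ are independent. The field $(\phi_{s+v}(x)-\phi_s(x))_{v,x}$ is independent of $\F_s$ and has the law of $(\phi_v(e^sx))_{v,x}$. Hence, for each $s$, there is a copy $D'$ of $D$, independent of $\F_s$, such that
\begin{equation}\label{eq:scaling}
D(f)=\int f(e^{-s}y)\,e^{-\gamma X_s(e^{-s}y)}\,D'(\mathrm dy).
\end{equation}

Put
\[
J_s(x)=\Big(1+e^{-s}\sup_{v\le s}|\nabla\phi_v(x)|\Big)^{2d}.
\]

\begin{lemma}[Many-to-one Lemma]\label{lem:mto}
For every $x$ and every functional $\Phi\ge0$,
\[
\E\big[e^{ds-\gamma X_s(x)}\Phi(X_v(x),v\le s)\big]=\E[\Phi(B_v,v\le s)],
\]
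and the same holds at bounded stopping times. Moreover, $J_s(x)$ is independent of the path $(X_v(x))_{v\ge0}$, and $\sup_s\E J_s(x)<\infty$.
\end{lemma}

\begin{proof}
The identity is Girsanov's theorem. Since $\nabla k(0)=0$, the Gaussian processes $\phi_\cdot(x)$ and $\nabla\phi_\cdot(x)$ are uncorrelated. The second is a martingale with variance $O(e^{2s})$ at time $s$, so Doob's inequality bounds $\E J_s(x)$.
\end{proof}

\begin{lemma}\label{lem:ballot}
For $a,s\ge1$, $\ell\ge-a$ and $h\ge0$, we have $\Prob(B>-a\text{ on }[0,s])\le as^{-1/2}$ and
\[
\Prob\big(B>-a\text{ on }[0,s],\ B>\ell\text{ on }[s/2,s],\ B_s-\ell\in[h,h+1]\big)\le Ca(h+1)s^{-3/2}.
\]
\end{lemma}

\begin{proof}
The first bound is the reflection principle. The same principle bounds the transition density of Brownian motion killed at $0$, from $y$ to $z$ in time $s/2$, by $Cyzs^{-3/2}$. Condition at time $s/2$, and use $B_{s/2}-\ell\le B_{s/2}+a$ together with $\E[B_{s/2}+a;\,B>-a\text{ on }[0,s/2]]=a$.
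\end{proof}

For a cube $Q$ with side comparable to $e^{-s}$, let $|u|_Q$ be the $C^{1/2}$ norm of $y\mapsto u(e^{-s}y)$ on $e^sQ$. Morrey's inequality states that, for Lipschitz $u$,
\begin{equation}\label{eq:morrey}
|u|_Q^{2d}\le Ce^{ds}\int_Q\big(|u|+e^{-s}|\nabla u|\big)^{2d}\dd x .
\end{equation}

\begin{lemma}\label{lem:morrey}
\textup{(i)} For $0<q\le2$ and such a cube $Q$,
\[
|e^{-\gamma X_s}|_Q^q\le C_qe^{ds}\int_Qe^{-q\gamma X_s}J_s\dd x,\qquad
\E|e^{-\gamma X_s}|_Q^q\le C_qe^{-ds+d(q-1)^2s}.
\]
\textup{(ii)} Let $u$ be a centred $C^1$ Gaussian field with $\E u(x)^2\le\sigma^2$ and $\E|\nabla u(x)|^2\le e^{2t}\sigma^2$ on $\Q$. Then $\Prob(\sup_\Q|u|>t\sigma)\to0$ as $t\to\infty$, uniformly over such fields.
\end{lemma}

\begin{proof}
(i) Apply \eqref{eq:morrey} to $u=e^{-\theta\gamma X_s}$ with $\theta=q/(2d)\le1$, and use $|u^{1/\theta}|_Q\le C|u|_Q^{1/\theta}$. The second bound follows from Lemma~\ref{lem:mto} and $\E e^{-q\gamma X_s(x)}=e^{-ds+d(q-1)^2s}$.

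(ii) Tile $\Q$ by cubes of side comparable to $e^{-t}$. For $n\ge2d$, \eqref{eq:morrey} and H\"older's inequality give $\E\sup_\Q|u|^n\le e^{dt}(C\sqrt n\,\sigma)^n$. Take $n=t$ and use Markov's inequality.
\end{proof}

For $1<p<2$, the von Bahr--Esseen inequality \cite{vBE} states that $\E|\sum\xi_m|^p\le2\sum\E|\xi_m|^p$ for martingale differences $\xi_m$. It has the following consequence.

\begin{lemma}\label{lem:vbe}
Let $u$ be a centred measurable field whose restrictions to sets at distance at least $\ell$ are independent. For $1<p<2$ and every bounded Borel set $A$,
\[
\E\Big|\int_Au\dd x\Big|^p\le C\ell^{d(p-1)}\int_A\E|u(x)|^p\dd x .
\]
\end{lemma}

\begin{proof}
Tile $\R^d$ by cubes of side $\ell$, and divide them into $2^d$ families according to the parities of their coordinates. Within a family the contributions are independent. Apply the von Bahr--Esseen inequality to each family and H\"older's inequality on each cube.
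\end{proof}

Finally, suppose that $d(1-1/p)<\alpha$, and that a random signed measure $\sigma$ and an event $E$ satisfy $\E[\one_E|\sigma(A)|^p]\le K^p|A|$ for all $A\in\bigcup_l\mathcal D_l$. Minkowski's inequality then gives
\begin{equation}\label{eq:norm}
\E\big[\one_E\|\sigma\|^p\big]^{1/p}\le CK\sum_{l\ge0}2^{-\alpha l+ld(1-1/p)}\le C'K .
\end{equation}

\section{Proof of the intermediate propositions}\label{sec:props}

\subsection{Localisation of paths}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
Fix $s\ge0$ and $b\in\R$. Let $\mathcal A$ be a set of paths on $[0,s]$, and let $E$ be an event on which $X_\cdot(x)\in\mathcal A$ for every $x\in\Q$. We claim that
\begin{equation}\label{eq:hit}
\Prob\Big(E,\ \min_{[s,s+1]}I\le b\Big)\le Ce^{\gamma b}\,\Prob\Big(B\in\mathcal A,\ \min_{[s,s+1]}B\le b+1\Big).
\end{equation}
Let $\underline X(x)=\min_{v\in[s,s+1]}X_v(x)$, and apply \eqref{eq:morrey} to the Lipschitz function $\min\{1,(b+1-\underline X)_+\}$. On the event in \eqref{eq:hit} this function takes the value $1$, so
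\[
1\le Ce^{ds}\int_\Q\one\{X_\cdot(x)\in\mathcal A,\ \underline X(x)\le b+1\}\,J_{s+1}(x)\dd x .
\]
Take expectations, and remove $J_{s+1}$ by independence. Let $\tau$ be the first time after $s$ at which the path is at most $b+1$, and apply Lemma~\ref{lem:mto} at $\tau\wedge(s+1)$. On $\{\tau\le s+1\}$, the resulting weight $e^{-d\tau+\gamma B_\tau}$ is at most $e^{-ds+\gamma(b+1)}$. This proves \eqref{eq:hit}.

Now fix $T\ge0$, and decompose according to the interval $[s,s+1]$, with $s=T,T+1,\dots$, in which $I$ first is at most $b$ after time $T$. For $s>T$, the relevant Brownian event is
\[
\Big\{B>-a\text{ on }[0,T],\ B>b\text{ on }[T,s],\ \min_{[s,s+1]}B\le b+1\Big\}.
\]
Given this event, the strong Markov property at $\tau$ shows that, with probability at least $c>0$, the first visit of $B$ to $b$ after $T$ occurs in $(s,s+2]$. These probabilities therefore sum to at most $C\Prob(B>-a\text{ on }[0,T])$. The term $s=T$ satisfies the same bound. We conclude that
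\[
\Prob\big(I>-a\text{ on }[0,T],\ I_s\le b\text{ for some }s\ge T\big)\le Ce^{\gamma b}\,\Prob(B>-a\text{ on }[0,T]).
\]
Taking $T=0$ and $b=-a$ bounds $\Prob(\Omega_a^c)$. If $\ell_j>-a$, taking $T=T_j/2$ and $b=\ell_j$ gives the bound $Cae^{-\gamma a}(1+|j|)^{-2}$, by Lemma~\ref{lem:ballot}. Summing over $j$ completes the proof.
\end{proof}

We record a consequence. For a box $A\subset\Q$, the variable
\[
\int_A(X_s+a)\one\{X_\cdot(x)>-a\text{ on }[0,s]\}\dd\mu_s
\]
is nonnegative, has mean $a|A|$, and converges to $D(A)$ on $\Omega_a$. By Fatou's lemma,
\begin{equation}\label{eq:tail}
\E[\one_{\Omega_a}D(A)]\le a|A|,\qquad\text{and so}\qquad\Prob(D(\Q)>z)\le\frac{C\log z}z\quad(z\ge2).
\end{equation}
For the second bound, take $a=1+\gamma^{-1}\log z$. In particular $D(\Q)$ has moments of every order $q<1$.

\subsection{Concentration}

Fix $p\in(1,2)$ with $d(1-1/p)<\alpha$. We call $H(s,z)$ \emph{harmonic} on a time interval if $H(s,z)=\E H(s',z+B_{s'-s})$ for $s\le s'$ in that interval. By Lemma~\ref{lem:mto},
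\[
N^H_s(\mathrm dx)=H(s,X_s(x)-b_t)\,\mu_s(\mathrm dx)
\]
is then a martingale.

\begin{lemma}\label{lem:block}
Let $T_j\le s_0<\dots<s_N\le2T_j$, with steps of length at most $1$. Let $H$ be harmonic on $[s_0,s_N]$, and suppose that $|H(s,z)|\le\lambda_m(1+|z|)^3$ for $s\in[s_m,s_{m+1}]$. Then
\[
\E\big[\one_{\Omega_{t,a}}\|N^H_{s_N}-N^H_{s_0}\|^p\big]^{1/p}\le C_a\frac{(1+|j|)^8}{\sqrt{T_j}}\Big(\frac1{T_j}\sum_{m<N}\lambda_m^p\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
Let $A\subset\Q$ be a cube and put $\xi_m=N^H_{s_{m+1}}(A)-N^H_{s_m}(A)$. Given $\F_{s_m}$, this is the integral of a centred field with range of dependence $e^{-s_m}$. Its conditional $L^p$ norm at $x$ is at most
\[
C\lambda_m\big(1+|X_{s_m}(x)-b_t|\big)^3e^{ds_m-\gamma X_{s_m}(x)}.
\]
Lemma~\ref{lem:vbe} gives
\[
\E\big[|\xi_m|^p\mid\F_{s_m}\big]\le C\lambda_m^p\int_A\big(1+|X_{s_m}-b_t|\big)^6e^{-(p-1)\gamma X_{s_m}}\dd\mu_{s_m}.
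\]
Let $E_m$ be the event that $I>-a$ on $[0,s_m]$ and $I>\ell_j$ on $[T_j/2,s_m]$. It belongs to $\F_{s_m}$ and contains $\Omega_{t,a}$. By Lemmas~\ref{lem:mto} and~\ref{lem:ballot},
\[
\E[\one_{E_m}|\xi_m|^p]\le C_a\lambda_m^p|A|\,T_j^{-3/2}\sum_{h\ge0}(h+1)\big(2+h+|\ell_j-b_t|\big)^6e^{-(p-1)\gamma(\ell_j+h)}.
\]
Now $|\ell_j-b_t|\le C_a(1+|j|)$ and $e^{-(p-1)\gamma\ell_j}\le C_a(1+|j|)^2T_j^{-(p-1)/2}$. The right-hand side is thus at most $C_a\lambda_m^p|A|(1+|j|)^8T_j^{-1-p/2}$. Apply the von Bahr--Esseen inequality to $\sum_m\one_{E_m}\xi_m$, and then use \eqref{eq:norm}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
By Proposition~\ref{prop:loc}, we may fix $a$ and work on $\Omega_{t,a}$. All $L^p$ bounds below refer to the norm $\|\cdot\|$ on this event, and we use time steps of length $1$, except for the last step of each interval.

For $H(s,z)=z$ we have $N_s^H=D_s-b_t\mu_s$, which tends to $D$. Summing Lemma~\ref{lem:block} over the blocks that meet $[rt,\infty)$ bounds $S_t(r)$ in $L^p$ by $C_a\sum_{2^{j+1}>r}(1+|j|)^82^{-j/2}$. This proves tightness.

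From now on, let
\[
H(s,z)=\sqrt t\;\E\sgn(z+B_{t-s})-c_0z,\qquad0\le s\le t,
\]
which is harmonic. Evaluating at $s=t$ gives
\[
Y_t=\sqrt t\,N_t^H-c_0S_t(1)+2t\,\one\{X_t<b_t\}\mu_t .
\]
By Lemmas~\ref{lem:mto} and~\ref{lem:ballot}, the last measure has expected mass $O_a(t^{-1/2}\log^2t)$ on $\Omega_a$, so it can be discarded. Since $\E\sgn(z+B_v)=c_0zv^{-1/2}+O(|z|^3v^{-3/2})$, we have
\begin{equation}\label{eq:H}
H(s,z)=c_0w(s/t)z+O\big(|z|^3\sqrt t\,(t-s)^{-3/2}\big).
\end{equation}
We split $[0,t]$ into three parts.

\emph{Early times.} For $s\le t/2$, \eqref{eq:H} gives $|H(s,z)|\le Ct^{-1}(1+s)(1+|z|)^3$. At the smallest of the times $T_j$, which lies in $[2,4)$, Lemma~\ref{lem:mto} gives $\E|N^H_{T_j}|(\Q)=O(t^{-1}\log^3t)$. The remaining part of $\sqrt t\,N^H_{\delta t}$ is bounded in $L^p$, through Lemma~\ref{lem:block}, by
\[
C_a\sum_{2^j\le\delta}(1+|j|)^8\,2^{j/2}.
\]
This tends to $0$ with $\delta$.

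\emph{Late times.} For $s\le t$ we have $|H(s,z)|\le C\sqrt{t/(1+t-s)}\,(1+|z|)$. Since $p<2$, Lemma~\ref{lem:block} with $j=-1$ bounds $\sqrt t\,(N_t^H-N^H_{(1-\delta)t})$ in $L^p$, for large $t$, by
\[
C_a\Big(\frac1t\sum_{1\le m\le\delta t+2}(t/m)^{p/2}\Big)^{1/p}\le C'_a\delta^{1/p-1/2}.
\]
This also tends to $0$ with $\delta$.

\emph{Intermediate times.} On $[r_mt,r_{m+1}t]$, the function $H(s,z)-c_0w(r_m)z$ is harmonic. By \eqref{eq:H}, it is at most $C_\delta n^{-1}(1+|z|)^3$ in absolute value when $t\ge n$. Lemma~\ref{lem:block} therefore bounds
\[
\sqrt t\,\big(N^H_{r_{m+1}t}-N^H_{r_mt}\big)-c_0w(r_m)\big(S_t(r_m)-S_t(r_{m+1})\big)
\]
in $L^p$ by $C_{a,\delta}n^{-1-1/p}$. The sum over $m<n$ tends to $0$ as $n\to\infty$. Together, the three parts prove the proposition.
\end{proof}

\subsection{Conditional expectation}

For $\re z\ge0$, put $\ee(z)=1-e^{-z}$. On this half-plane, $\ee$ is $1$-Lipschitz, $|\ee|\le2$, $\re\ee\ge0$ and $|1-\ee|\le1$. Expanding a product gives
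\begin{equation}\label{eq:e}
\Big|\ee\Big(\sum_mz_m\Big)-\sum_m\ee(z_m)\Big|\le\sum_{m<m'}|\ee(z_m)\,\ee(z_{m'})| .
\end{equation}
Define
\[
\psi(\lambda)=\E\,\ee\big(\lambda D([0,1]^d)\big),\qquad\re\lambda\ge0 .
\]
We first show that, for small weights, the Laplace functional of $D$ is that of an independently scattered measure.

\begin{lemma}\label{lem:additive}
There is $\theta\in(0,1)$ with the following property. Let $u$ be a complex function with $\re u\ge0$, which vanishes outside finitely many of the unit lattice cubes $Q$ and is $C^{1/2}$ on each of them. Then
\begin{align}
\Big|\E\,\ee(D(u\one_Q))-\int_Q\psi(u)\dd y\Big|&\le C|u|_Q^{1+\theta},\label{eq:one}\\
\Big|\E e^{-D(u)}-\exp\Big(-\int\psi(u)\dd y\Big)\Big|&\le C\sum_Q|u|_Q^{1+\theta}.\label{eq:many}
\end{align}
\end{lemma}

\begin{proof}
We begin with two moment bounds. For $q<1$ and a dyadic cube $A$ of side $2^{-l}$, apply \eqref{eq:scaling} with $s=l\log2$. Lemma~\ref{lem:morrey}(i) and \eqref{eq:tail} give
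\begin{equation}\label{eq:m1}
\E D(A)^q\le C_q2^{-ld+ld(1-q)^2}.
\end{equation}
Next, let $1<p<2$ with $d(p-1)^2<1$. Let $A,A'$ be boxes of bounded diameter, at bounded distance from each other, and separated by a coordinate hyperplane. We claim that
\begin{equation}\label{eq:m2}
\E\big[(D(A)D(A'))^{p/2}\big]\le C .
\end{equation}
By stationarity, we may take the hyperplane to be $\{x_1=0\}$. To $(x,x')\in A\times A'$ associate the first level $l\ge0$ at which the dyadic cubes containing $x$ and $x'$ have disjoint closures. These cubes are at distance between $2^{-l}$ and $C2^{-l}$, on opposite sides of the hyperplane. Hence there are $O(2^{l(d-1)})$ such pairs at level $l$. For each pair, the two $D'$-masses in \eqref{eq:scaling}, with $s=l\log2$, are independent and have finite moments of order $p/2$. By Lemma~\ref{lem:morrey}(i) and the Cauchy--Schwarz inequality, the pair contributes $O(2^{-ld+ld(p-1)^2})$. Since $z\mapsto z^{p/2}$ is subadditive, summing over pairs and levels proves \eqref{eq:m2}.

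We now prove \eqref{eq:one}. Put $\epsilon=|u|_Q$; we may assume that $\epsilon\le1$. Divide $Q$ into cubes $A$ of side $2^{-l}$, and let $u_A$ be the value of $u$ at the centre of $A$. By \eqref{eq:e}, \eqref{eq:m2} and $|\ee(z)|\le2|z|^{p/2}$,
\begin{equation}\label{eq:split}
\E\,\ee(D(u\one_Q))=\sum_A\E\,\ee(D(u\one_A))+O(4^{ld}\epsilon^p).
\end{equation}
By \eqref{eq:m1}, replacing $u$ by $u_A$ on each $A$ costs $O((\epsilon2^{-l/2})^q2^{ld(1-q)^2})$ in total. Applying \eqref{eq:split} to the constant function $u_A$, and using stationarity, gives
\[
\E\,\ee(u_AD(A))=2^{-ld}\psi(u_A)+O(2^{ld}\epsilon^p).
\]
Finally, $|\psi(\lambda)-\psi(\lambda')|\le C_q|\lambda-\lambda'|^q$, which compares $\sum_A2^{-ld}\psi(u_A)$ with the integral. The total error is
\[
O\big(4^{ld}\epsilon^p+(\epsilon2^{-l/2})^q2^{ld(1-q)^2}\big).
\]
Choose $2^{-l}$ comparable to $\epsilon^{(p-1)/(4d)}$, and then $q$ close to $1$. Both terms are then $O(\epsilon^{1+\theta})$ for some $0<\theta<p-1$.

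For \eqref{eq:many}, we argue as in the Chen--Stein method \cite{AGG}. Enumerate the cubes as $Q_1,Q_2,\dots$, and put $\xi_m=\ee(D(u\one_{Q_m}))$. In $\E\prod_m(1-\xi_m)$, replace the factors by $e^{-\E\xi_m}$ one at a time, starting from the last. All factors have modulus at most $1$, so the $m$th replacement costs at most
\[
\Big|\E\Big[(\xi_m-\E\xi_m)\prod_{m'<m}(1-\xi_{m'})\Big]\Big|+|\E\xi_m|^2 .
\]
If the cubes touching $Q_m$ are removed from the product, the expectation vanishes by independence. Removing them costs at most the sum, over these cubes, of $\E|\xi_m\xi_{m'}|+\E|\xi_m|\,\E|\xi_{m'}|$. By \eqref{eq:m2} with exponent $1+\theta$, and by \eqref{eq:tail}, the total cost is $O(\sum_Q|u|_Q^{1+\theta})$. It remains to apply \eqref{eq:one} to each $\E\xi_m$, since $e^{-z}$ is $1$-Lipschitz on $\re z\ge0$.
\end{proof}

The scaling relation now determines $\psi$ near the origin.

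\begin{lemma}\label{lem:psi}
There are real constants $A_0$ and $\beta$ such that, for $\re\lambda\ge0$ and $\lambda\ne0$,
\[
\psi(\lambda)=\lambda\big(-A_0\log\lambda+\beta+\epsilon(\lambda)\big),
\]
where $|\epsilon(\lambda)|\le C/\log(1/|\lambda|)$ if $|\lambda|\le1/2$, and $|\epsilon(\lambda)|\le C(1+\log_+|\lambda|)$ in general.
\end{lemma}

\begin{proof}
Apply \eqref{eq:scaling} with $s=\log2$ to the unit cube. Split $[0,2]^d$ into unit cubes by \eqref{eq:e} and \eqref{eq:m2}, and apply \eqref{eq:one} conditionally on $\F_s$. Lemma~\ref{lem:morrey}(i) bounds the expected error, and we obtain
\[
\psi(\lambda)=2^d\,\E\psi\big(\lambda e^{-\gamma X_s(0)}\big)+O(|\lambda|^{1+\theta}).
\]
Put $h(z)=e^z\psi(e^{-z})$. This function is continuous on the strip $|\im z|\le\pi/2$ and holomorphic inside. We have $|h(z)|\le2e^{\re z}$, and \eqref{eq:tail} gives $|h(z)|\le C(1+|\re z|)^2$. Let $\mathfrak n$ be the density of $\gamma B_{\log2}$, and let convolutions act on the real part of $z$. By Lemma~\ref{lem:mto},
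\[
R:=h-h*\mathfrak n\qquad\text{satisfies}\qquad|R(z)|\le Ce^{-\theta|\re z|}.
\]

Let $h_1=h*\mathfrak n$. On each horizontal line, $(1-\hat{\mathfrak n})\hat h_1=\hat{\mathfrak n}\hat R$ as tempered distributions. Multiply by $-v^2/(1-\hat{\mathfrak n}(v))$, which is smooth and has derivatives of polynomial growth. This shows that $h_1''$ is the convolution of $R$ with a fixed Schwartz function. Hence $h_1''(x+iy)=O((1+|x|)^{-3})$, uniformly in $y$. Integrating twice and adding $R$, we get
\[
h(x+iy)=A(y)x+\beta(y)+O(1/x)\qquad(x\to+\infty),
\]
again uniformly in $y$.

As $x\to\infty$, the functions $h(z+x+1)-h(z+x)$ converge locally uniformly on the closed strip to $A(\im z)$. This limit is holomorphic and depends only on $\im z$, so it is a constant $A_0$. In the same way, the limit $\beta(\im z)-iA_0\im z$ of $h(z+x)-A_0(z+x)$ is a constant $\beta$. Both constants are real, since $h$ is real on $\R$. This proves the bound for small $\lambda$. The other bound follows from $|\psi|\le2$.
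\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cond}]
For now let $f$ be complex, smooth on $\Q$ and zero outside $\Q$, with $\re f\ge0$. Let $T\to\infty$ and $1\le L\le C\sqrt T$. We claim that, in probability,
\begin{multline}\label{eq:laplace}
\E\big[e^{-LD(f)}\mid\F_T\big]\\
=\exp\Big(-L\int f\,\big[A_0(\gamma X_T-\log L-\log f)+\beta\big]\dd\mu_T\Big)+o(1).
\end{multline}
By \eqref{eq:scaling}, $LD(f)=D'(u)$, where $u(y)=Lf(e^{-T}y)e^{-\gamma X_T(e^{-T}y)}$. We discard the lattice cubes that meet the boundary of $e^T\Q$. They correspond to a part of $\Q$ of volume $O(e^{-T})$. By \eqref{eq:tail} and Lemma~\ref{lem:mto}, this changes both sides of \eqref{eq:laplace} negligibly.

Apply \eqref{eq:many} conditionally on $\F_T$. By Lemma~\ref{lem:morrey}(i), the error is at most
\[
CL^{1+\theta}\int_\Q e^{-\theta\gamma X_T}J_T\dd\mu_T .
\]
By Lemmas~\ref{lem:mto} and~\ref{lem:ballot}, its expectation on $\Omega_a$ is $O_a(T^{(1+\theta)/2-3/2})=o(1)$.

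By Lemma~\ref{lem:psi}, $\int\psi(u)\dd y$ is equal to the integral in \eqref{eq:laplace}, multiplied by $L$, up to an error at most $L\int|f|\,|\epsilon(Lfe^{-\gamma X_T})|\dd\mu_T$. Where $\gamma X_T\ge2\log T$, the integrand is $O(1/\log T)$, and $\E[\one_{\Omega_a}\mu_T(\Q)]=O_a(T^{-1/2})$. On $\Omega_a$, the integrand is $O_a(\log T)$ at the remaining points, whose expected $\mu_T$-mass is $O_a(T^{-3/2}\log^2T)$. The error thus tends to $0$ in probability on $\Omega_a$. Since $a$ is arbitrary, \eqref{eq:laplace} follows.

First take $L=1$ and $f=\one_\Q$. Letting $T\to\infty$ in \eqref{eq:laplace} gives $e^{-D(\Q)}=e^{-A_0\gamma D(\Q)}$. Since $D(\Q)>0$, we find that $A_0=1/\gamma$.

Now take $T=rt$ and $L=\sqrt t$, and replace $f$ by $-if$ with $f$ real. Then $\gamma^{-1}\log L=b_t$ and $\log(-if)=\log|f|-\frac{i\pi}2\sgn f$. Multiply \eqref{eq:laplace} by $\exp(-i\sqrt t\,(D_{rt}-b_t\mu_{rt})(f))$, which is $\F_{rt}$-measurable and has modulus one. We obtain
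\[
\E\big[e^{iS_t(r)(f)}\mid\F_{rt}\big]=\exp\big(\sqrt t\,\mu_{rt}(\Psi(f))\big)+o(1).
\]
The proposition follows from \eqref{eq:SH}.
\end{proof}

\subsection{Change of regularisation}

\begin{proof}[Proof of Proposition~\ref{prop:moll}]
Let $T=t-(2C_0+4)\log t$, and write
\[
\phi*\rho_t=\phi_T+\varrho+\chi,\qquad\varrho=\phi_T*\rho_t-\phi_T,\qquad\chi=(\phi-\phi_T)*\rho_t .
\]
The first and second derivatives of $\phi_T$ have standard deviations $O(e^T)$ and $O(e^{2T})$. By admissibility, $\varrho$ and $e^{-t}\nabla\varrho$ therefore have standard deviations $O(t^{2C_0}e^{T-t})=O(t^{-4})$. By Lemma~\ref{lem:morrey}(ii), $\sup_\Q|\varrho|\le t^{-2}$ with probability tending to $1$.

The field $\chi$ is stationary and independent of $\F_T$, with range of dependence at most $2e^{-T}$ for large $t$. Its variance $v$ satisfies $T+v=\Var(\phi*\rho_t)+O(t^{-3})$, so $v=O(\log t)$. Define
\[
\tilde\mu=e^{\gamma\chi-dv}\mu_T,\qquad\tilde D=(X_T+\gamma v-\chi)\,\tilde\mu .
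\]
We have $\E\tilde\mu(\Q)=O(1)$ and $\E|\tilde D|(\Q)=O(\sqrt t)$. Hence $\mu_t^\phi-\tilde\mu$ and $D_t^\phi-\tilde D$ have total variation $O(t^{-3/2})$ in probability.

Given $\F_T$, the measures $\tilde\mu-\mu_T$ and $\tilde D-D_T$ have centred densities. Let $\sigma$ be either of them, and let $1<p<2$. Lemma~\ref{lem:vbe} gives
\[
\E\big[|\sigma(A)|^p\mid\F_T\big]\le C(1+v)^pe^{dp(p-1)v}\int_A(1+|X_T|)^pe^{-(p-1)\gamma X_T}\dd\mu_T .
\]
By Lemmas~\ref{lem:mto} and~\ref{lem:ballot}, the integral has expectation $O_{a,p}(|A|t^{-3/2})$ on the event $\{I>-a\text{ on }[0,T]\}$. Take $p$ so close to $1$ that $d(1-1/p)<\alpha$ and the resulting bound is $O_a(|A|t^{-5p/4})$. Then \eqref{eq:norm} and Proposition~\ref{prop:loc} give $t\|\sigma\|\to0$ in probability.

The last paragraph applies equally with $\chi$ replaced by $\phi_t-\phi_T$, in which case $\tilde\mu=\mu_t$ and $\tilde D=D_t$. The triangle inequality completes the proof.
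\end{proof}

\end{document}
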